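\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\reals{\mathbb{R}}
\def\K{\mathcal{K}}
\def\N{\mathcal{N}}
\def\tO{\tilde{O}}
\def\tr{\operatorname{tr}}
\def\eps{\epsilon}
\def\probe{\textnormal{\textsc{Probe}}}
\def\ins{\textnormal{\textsc{Insert}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\title{Convex Optimization in $n^{2.55}$ Time: \\ Replacing the Newton Step by a Sample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that minimizes any Lipschitz convex function on $\reals^n$ to high accuracy in $\tO(n^{2.55})$ arithmetic operations, using $\tO(n)$ subgradients and $\tO(n^{3/2})$ function values. The best published bound is cubic. For linear optimization over a convex body given by a membership oracle, the algorithm has the same running time and makes a nearly optimal $\tO(n^2)$ queries. It is a cutting plane method whose center is computed only $\tO(\sqrt n)$ times, as in an interior point method. In between, the center is known only through Gaussian samples. We show that such samples suffice for optimization, and that each costs $\tO(n^{3/2})$ operations, much less than a matrix-vector product.
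\end{abstract}

\section{Introduction}

Three families of polynomial time methods apply to general convex programs. Interior point methods need only $\tO(\sqrt n)$ Newton steps, provided a good barrier can be evaluated \cite{NN}. Simulated annealing needs the same number of temperatures and only a membership oracle, but each temperature is expensive \cite{KV}. Abernethy and Hazan \cite{AH}, seeking a faster algorithm in the membership model, showed that these two methods trace the same curve: annealing samples from a distribution whose mean is the point that Newton's method computes.

The fastest general methods belong to the third family, cutting planes. Following Vaidya \cite{V}, the algorithms of Lee, Sidford and Wong \cite{LSW} and of Jiang, Lee, Song and Wong \cite{JLSW} use $\tO(n)$ separation queries and $\tO(n^3)$ operations. Lee, Sidford and Vempala \cite{LSV} obtained the same running time with $\tO(n^2)$ membership queries, and Vempala \cite{Vem} recently proved that $\Omega(n^2/\log^2 n)$ such queries are necessary. The number of queries is therefore settled, and what remains is the running time. The cubic cost has a simple source. There are $n$ cuts, each depends on the earlier ones, and each must be multiplied by an $n\times n$ matrix to find the next center.

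In this paper we exploit the correspondence between Newton steps and samples in an unusual direction: a sample around the center can be much cheaper than the center. Specifically,
\begin{enumerate}
\item We show that convex minimization needs only \textbf{noisy access to the center} of a cutting plane method. In the local norm, where one cut moves the center by at most $1$, the noise may have length $\sqrt n$ up to logarithmic factors.
\item We give a data structure that supplies this access in $\tO(n^{3/2})$ operations per sample, for adaptively chosen cuts. It consumes $\tO(n^{3/2})$ dense Gaussian vectors in total, too many to generate within our time bound. We show that used vectors can be \textbf{recycled} into exactly independent ones.
\item We obtain an algorithm whose cost is that of $\tO(\sqrt n)$ products of an $n\times n$ matrix with an $n\times\sqrt n$ matrix.
\end{enumerate}

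\paragraph*{The Problem and the Result}
Let $f:\reals^n\to\reals$ be convex and $1$-Lipschitz, with a minimizer $x^*$ in the unit ball. A \emph{value query} at $x$ returns $f(x)$ up to an error $\delta$. A \emph{cut query} at $x$ returns an affine function $\ell\le f$ with $\ell(x)\ge f(x)-\delta$, and may use fresh randomness to choose it. A subgradient gives a cut with $\delta=0$.

We count arithmetic operations on reals, including square roots, comparisons, and uniform or Gaussian draws. The notation $\tO$ hides powers of $\log(n/\eps)$. Let $\omega_{1/2}$ be the exponent of matrix multiplication when two of the three dimensions are $n$ and the third is $\sqrt n$. It does not depend on which dimension is small, and $\omega_{1/2}<2.05$ \cite{LG}.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $0<\eps\le 1/2$ and $\delta\le(\eps/n)^{C'}$, where $C'$ is an absolute constant. There is a randomized algorithm that, with probability at least $1-\eps/n$, finds $y$ with $f(y)\le f(x^*)+\eps$. It makes $\tO(n)$ cut queries and $\tO(n^{3/2})$ value queries, and its number of operations is
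\[
\tO\big(n^{1/2+\omega_{1/2}+o(1)}\big)\le\tO(n^{2.55}).
\]
\end{theorem}

\begin{corollary}\label{cor:body}
Let $\K$ be a convex body lying between the balls of radii $r$ and $1$ about the origin, and let $\hat\theta$ be a unit vector. With high probability we can find a point of $\K$ that minimizes $\hat\theta^\top x$ to within $\eps$ in $\tO(n^{2.55})$ operations, using either
\begin{enumerate}
\item[(a)] $\tO(n)$ separation queries and $\tO(n^{3/2})$ membership queries, or
\item[(b)] $\tO(n^2)$ membership queries.
\end{enumerate}
Here $\tO$ also hides powers of $\log(1/r)$.
\end{corollary}

In (b) the oracle reads its query from $n$ memory cells, and we pay for every write to these cells. Most of our queries differ from the preceding one in at most two coordinates.

We note two limitations. The number of cuts is nearly optimal, but we do not know whether the same time is possible with $\tO(n)$ value queries. Also, Jiang et al.\ \cite{JLSW} conjecture that cubic time is necessary for the feasibility problem, where neither function values nor an interior point is given. Our result does not cover that problem.

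\subsection{Preliminaries}

For $M\succ0$ write $\|x\|_M^2=x^\top Mx$ and $E_M=\{x:\|x\|_M\le1\}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
M\succeq\sum_i \frac{a_ia_i^\top}{b_i}\quad\Longrightarrow\quad\Big\|\sum_i\phi_ia_i\Big\|_{M^{-1}}^2\le\sum_ib_i\phi_i^2 .
\end{equation}

Let $\lambda=\lceil C\log_2(n/\eps)\rceil$ for a large absolute constant $C$. Then $\lambda$ exceeds every constant that we need, and every fixed polynomial in $n,\lambda,1/\eps$ that we meet is at most $2^{\lambda/2}$. We call such quantities \emph{polynomially bounded}. We assume $\delta\le2^{-8\lambda}$ and fix
\[
\eta=\lambda^{-2},\qquad \sigma=\frac1{\lambda\sqrt n},\qquad p=\frac1{\lambda^5\sqrt n},\qquad q=\frac p{1000},\qquad \tau=p\sigma,\qquad T=\frac\lambda\tau=\lambda^7n .
\]

The \emph{history} consists of everything the algorithm has seen so far. It excludes the unread part of the stored Gaussian vectors of Section~\ref{sec:sampler}. An event holds \emph{w.h.p.}\ if, given the history, it fails with probability at most $2^{-3\lambda}$. We use polynomially many such events, and at each step we assume that the earlier ones occurred. Gaussian concentration gives, for any centered Gaussian vector $G$ and any Euclidean seminorm,
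\begin{equation}\label{eq:tail}
\P\Big(\|G\|>\tfrac{\lambda}{10}\,(\E\|G\|^2)^{1/2}\Big)\le2^{-10\lambda}.
\end{equation}

\subsection{Structure of this paper}

Section~\ref{sec:gauss} shows how much noise a Gaussian inside a convex set can absorb. Section~\ref{sec:cut} describes a cutting plane method that sees its center only through such noise, and Section~\ref{sec:sampler} shows how to produce the noisy centers quickly. Section~\ref{sec:main} combines the three and discusses related ideas. The appendices contain the reductions between oracles.

\section{An Overview of Gaussian Measures on Convex Sets}\label{sec:gauss}

Let $\Phi$ be the standard normal distribution function. We use three classical inequalities.

\begin{theorem}\label{thm:classical}
Let $G\sim\N(0,\Sigma)$, let $C,C'$ be closed convex sets, and suppose that $\P(G\in C)\ge\Phi(a)$ and $\P(G\in C')\ge\Phi(a')$.
\begin{enumerate}
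\item (Isoperimetry \cite{Bor,ST}.) If $\Sigma\preceq M^{-1}$ and $t\ge0$, then $\P(G\in C+tE_M)\ge\Phi(a+t)$.
\item (Ehrhard \cite{Ehr}.) For $t\in[0,1]$, $\P(G\in tC+(1-t)C')\ge\Phi(ta+(1-t)a')$.
\item (Hypercontractivity \cite{Nel}.) If $G'$ is a $\rho$-correlated copy of $G$, with $\rho\in[0,1]$, and $F$ takes values in $[0,1]$, then $\E[F(G)F(G')]\le(\E F(G))^{2/(1+\rho)}$.
\end{enumerate}
\end{theorem}

Our algorithm will keep a Gaussian that places mass at least $\Phi(1)$ on a sublevel set of $f$. The first lemma says that cooling the Gaussian preserves this property.

\begin{lemma}\label{lem:cool}
Let $X,Y$ be independent centered Gaussian vectors and let $C$ be closed and convex. If $\P(X+Y\in C)\ge\Phi(1)$, then $\P(X\in C)\ge\Phi(1)$ and $0\in C$.
\end{lemma}
\begin{proof}
The set $H=\{(x,u):\Phi(u)\le\P(X+x\in C)\}$ is closed by Fatou's lemma and convex by Ehrhard's inequality. For an independent $U\sim\N(0,1)$ we have $\P((Y,U)\in H)=\P(X+Y\in C)\ge\Phi(1)$. A closed halfspace that misses the point $(0,1)$ contains $(Y,U)$ with probability less than $\Phi(1)$. Hence $(0,1)\in H$, which is the first claim. Applying it to the pair $(0,X+Y)$ gives the second.
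\end{proof}

Next we define the kind of error that our sampler makes.

\begin{definition}
A random vector $\xi$ is an \emph{$M$-blur} if, given the history, with probability at least $1-2^{-5\lambda}$,
\[
\xi\in\operatorname{conv}\{0,G_1,\dots,G_{2\lambda}\}+\eta E_M,
\]
where each $G_j$ is a centered Gaussian vector with covariance at most $\eta^2M^{-1}$. The $G_j$ need not be independent.
\end{definition}

A blur can have $M$-norm about $\eta\sqrt n$. However, by \eqref{eq:tail}, for every vector $u$ determined by the history,
\begin{equation}\label{eq:blur}
|u^\top\xi|\le\|u\|_{M^{-1}}/\lambda\qquad\text{w.h.p.}
\end{equation}
The following lemma extends this from a halfspace to an arbitrary convex set, once the set is measured by a wider Gaussian. It compares the two covariances only in trace, which is all that our cutting plane method will guarantee.

\begin{lemma}\label{lem:absorb}
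Suppose $M\preceq\Lambda$ and $p^2\tr(\Lambda M^{-1})\le1$. Let $Z\sim\N(0,\sigma^2\Lambda^{-1})$, and let $C$ be a compact convex set, determined by the history, with $\P(Z\in C)\ge\Phi(1)-q$. If $\xi$ is an $M$-blur, then w.h.p.\ over $\xi$,
\[
\P_Z\big(Z+\tau\xi\in C+\tfrac\tau2E_M\big)\ge\Phi(1)+q .
\]
\end{lemma}
\begin{proof}
Let $G$ be one of the Gaussians $G_j$, with $Z$ independent of it. Choose coordinates in which $Z$ is standard, and let $S$ be the covariance of $\tau G$. Then $S^{1/2}MS^{1/2}\preceq\tau^2\eta^2I$ and $\tr S\le p^2\eta^2\tr(\Lambda M^{-1})\le1$. The vector $Z+\tau G$ has the same law as
\[
(I+S)^{1/2}Z=Z+S^{1/2}RZ,\qquad R=S^{1/2}\big(I+(I+S)^{1/2}\big)^{-1}.
\]
We have $\E\|S^{1/2}RZ\|_M^2\le\tau^2\eta^2\tr R^2\le\tau^2\eta^2$. With $C_1=C+\frac\tau8E_M$, inequality \eqref{eq:tail} therefore gives $\P(Z+\tau G\in C_1)\ge\Phi(1)-2q$.

Consider the set of shifts
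\[
W=\{x:\ \P_Z(Z+\tau x\in C_1)\ge\Phi(1)-3q\}.
\]
It is closed, contains $0$, and is convex by Ehrhard's inequality. Averaging over $G$ shows that $\P(G\in W)\ge q\ge2^{-\lambda}$. By isoperimetry, $G\in W+\lambda\eta E_M$ except with probability $2^{-10\lambda}$. This holds for each $G_j$, so by convexity $\xi\in W+\frac18E_M$ w.h.p. For such a $\xi$,
\[
\P_Z\big(Z+\tau\xi\in C+\tfrac\tau4E_M\big)\ge\Phi(1)-3q.
\]
Finally $\frac\tau4E_M\supseteq\frac p4\,\sigma E_\Lambda$. By isoperimetry for $Z$, adding this set raises $\Phi^{-1}$ of the lower bound by $p/4$. Since $\Phi'\ge0.18$ on $[0.9,1.25]$, the bound itself rises by at least $45q$.
\end{proof}

The gain in Lemma~\ref{lem:absorb} is only $q\approx n^{-1/2}$, so we will have to detect bad events of that probability. A polylogarithmic number of Gaussian vectors is enough for this.

\begin{lemma}\label{lem:hit}
From $500\lambda^3$ independent copies of a centered Gaussian vector $Z$ one can form, in $\tO(n^{3/2})$ operations, $\tO(\sqrt n)$ vectors that are each distributed as $Z$ and have the following property. Let $F$ take values in $[0,1]$ with $\E F(Z)\ge q$, and mark each formed vector $z$ independently with probability $F(z)$. Then w.h.p.\ some vector is marked.
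\end{lemma}
\begin{proof}
Take copies $Z_{i,j}$ for $i\le\lambda$ and $j\le100\lambda$. For a tuple $J=(j_1,\dots,j_\lambda)$ put $Z_J=\lambda^{-1/2}\sum_iZ_{i,j_i}$. Let $Y$ be the average of $F(Z_J)$ over all tuples, and let $\bar q=\E Y\ge e^{-\lambda}$. Two random tuples agree in $h\sim\mathrm{Bin}(\lambda,1/(100\lambda))$ places, and their vectors are then $(h/\lambda)$-correlated. Hypercontractivity gives
\[
\E Y^2\le\E\,\bar q^{\,2-2h/\lambda}\le\bar q^{\,2}\,\E e^{2h}\le1.07\,\bar q^{\,2}.
\]
By Chebyshev's inequality, $Y\ge\bar q/2$ with probability at least $0.72$. So $\lceil4/q\rceil$ random tuples produce a mark with probability at least $0.72(1-e^{-2})>1/2$. Repeat $5\lambda$ times with new copies.
\end{proof}

\section{A Cutting Plane Method with a Least-Squares Center}\label{sec:cut}

Let $Q$ be an unknown ball of radius $\eps$ inside the ball of radius $2$ about the origin. The method keeps $m$ affine functions $s_i(x)=\beta_i-a_i^\top x$ that are nonnegative on $Q$. Each has a \emph{scale} $b_i\in\{1,2,4,\dots\}$ and a \emph{force} $\kappa_i\in\reals$. Define
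\[
V(x)=\sum_{i=1}^m\Big(\frac{s_i(x)^2}{2b_i}-\kappa_is_i(x)\Big),\qquad
M=\sum_{i=1}^m\frac{a_ia_i^\top}{b_i},\qquad
\Lambda=\sum_{i=1}^ma_ia_i^\top,\qquad B=\sum_{i=1}^mb_i .
\]
The \emph{center} is $\mu=\arg\min V$, so the Boltzmann distribution proportional to $e^{-V}$ is $\N(\mu,M^{-1})$. We start with the $2n$ functions $1\pm x_j/2$, with $b_i=1$ and $\kappa_i=\lambda$. Constraints are never removed, so $\Lambda$ only grows, and $M\preceq\Lambda$.

The method does not know $\mu$. For $t\in\{0,2\}$ it may call $\probe(t)$, which returns a point
\[
P=\mu+tG+\xi
\]
together with all the slacks $s_i(P)$. Here $G\sim\N(0,M^{-1})$ given the history, and $\xi$ is an $M$-blur.

Call $s(x)=\beta-a^\top x$ \emph{admissible} if
\[
s\ge0\text{ on }Q,\qquad |s(\mu)|\le1/\lambda,\qquad \eta/2\le\|a\|_{M^{-1}}\le\eta .
\]
Algorithm~\ref{alg:insert} adds such a constraint, and then softens every constraint whose slack has outgrown its scale.

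\begin{algorithm}[h]
Append $s$ with scale $1$ and force $\lambda$\label{line:add}\\
$P\leftarrow\probe(0)$ and $\mathcal S\leftarrow\{i:|s_i(P)|>b_i\}$\\
$P'\leftarrow\probe(0)$\\
For each $i\in\mathcal S$, set $\kappa_i\leftarrow\kappa_i-s_i(P')/(2b_i)$ and then $b_i\leftarrow2b_i$\label{line:soften}
\caption{$\ins(s)$}\label{alg:insert}
\end{algorithm}

The analysis uses the potential $\Psi=-\min V$. Adding a constraint changes it by little, while softening lowers it in proportion to the scale.

\begin{lemma}\label{lem:step}
Suppose $|s_i(\mu)|\le1.1b_i$ for all $i$, and let $s$ be admissible. Then w.h.p.\ the same bound holds after $\ins(s)$, and moreover:
\begin{enumerate}
\item line~\ref{line:add} changes $\Psi$ by at most $2$ in absolute value;
\item if line~\ref{line:soften} increases $B$ by $\Delta$, then it lowers $\Psi$ by an amount in $[\Delta/5,\Delta]$, and it changes each force by at most $1$.
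\end{enumerate}
\end{lemma}
\begin{proof}
Let $M_+=M+aa^\top$. Line~\ref{line:add} moves the center by $-(\lambda-s(\mu))M_+^{-1}a$, which has $M_+$-norm at most $2/\lambda$. It changes $\Psi$ by
\[
\lambda s(\mu)-\tfrac12s(\mu)^2+\tfrac12(\lambda-s(\mu))^2\|a\|^2_{M_+^{-1}}\in[-2,2].
\]
From here on $V,\mu,M,b_i$ refer to the state after line~\ref{line:add}. By \eqref{eq:cs}, $\|a_i\|_{M^{-1}}\le\sqrt{b_i}$, so now $|s_i(\mu)|\le1.2b_i$. By \eqref{eq:blur}, both probes report each slack with error at most $\sqrt{b_i}/\lambda$. Thus $|s_i(\mu)|\le1.01b_i$ for $i\notin\mathcal S$, and $\tilde s_i:=s_i(P')$ satisfies $0.98b_i\le|\tilde s_i|\le1.21b_i$ for $i\in\mathcal S$. This bounds the change in the forces.

Line~\ref{line:soften} replaces $V$ by
\[
V'(x)=V(x)+\sum_{i\in\mathcal S}\frac{\tilde s_i^2-(s_i(x)-\tilde s_i)^2}{4b_i}.
\]
Let $H=\sum_{i\in\mathcal S}a_ia_i^\top/(2b_i)$ and $\xi=P'-\mu$. The new Hessian is $M'=M-H\succeq H$, and $\nabla V'(\mu)=H\xi$. So the center moves by $-M'^{-1}H\xi$. Apply \eqref{eq:blur} to $u=HM'^{-1}a_j$, which is fixed before $P'$ is drawn. As $HM^{-1}H\preceq M'$, the $j$th slack changes by at most $\|a_j\|_{M'^{-1}}/\lambda\le\sqrt{2b_j}/\lambda$. Since the scales in $\mathcal S$ have doubled, the bound on the slacks is restored.

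The decrease of $\Psi$ equals $V'(\mu)-V(\mu)-\frac12\|H\xi\|^2_{M'^{-1}}$. Since $HM'^{-1}H\preceq H$, it lies between
\[
\sum_{i\in\mathcal S}\frac{\tilde s_i^2-2(s_i(\mu)-\tilde s_i)^2}{4b_i}\ge\frac\Delta5\qquad\text{and}\qquad\sum_{i\in\mathcal S}\frac{\tilde s_i^2}{4b_i}\le\Delta. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:cut}
Along any sequence of admissible insertions, as long as the events of Lemma~\ref{lem:step} occur,
\[
m<T,\qquad \tr(\Lambda M^{-1})\le B\le6\lambda m,\qquad \frac\lambda2\le\kappa_i\le2\lambda,\qquad \frac{I}{12\lambda m}\preceq M\preceq\Lambda\preceq\Big(\frac{\lambda m}\eps\Big)^2I .
\]
Also $\|\mu\|$ is polynomially bounded.
\end{proposition}
\begin{proof}
We argue by induction while $m\le T$. Initially $\Psi\le2n\lambda$, so Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:energy}
\Psi+(B-m)/5\le\lambda m .
\end{equation}
An insertion at most doubles each scale, so $b_i\le12\lambda T$ and $|\kappa_i-\lambda|\le\log_2b_i\le\lambda/2$. The multipliers $\nu_i=\kappa_i-s_i(\mu)/b_i$ are therefore at least $1$. Optimality of $\mu$ says that $\sum_i\nu_ia_i=0$, so $\sum_i\nu_is_i$ is a constant function. For every $x\in Q$,
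\[
\Psi=\sum_i\Big(\nu_is_i(\mu)+\frac{s_i(\mu)^2}{2b_i}\Big)\ge\sum_i\nu_is_i(x)\ge\sum_is_i(x)\ge0 .
\]
With \eqref{eq:energy} this gives $B\le6\lambda m$, and $\sum_is_i(x)\le\lambda m$ on $Q$. Hence for $x,x'\in Q$,
\[
\|x-x'\|_\Lambda^2=\sum_i(s_i(x)-s_i(x'))^2\le2\lambda^2m^2,
\]
which is the upper bound on $\Lambda$. The initial constraints give the lower bound on $M$ and, through $|s_i(\mu)|\le1.1b_i$, the bound on $\|\mu\|$. By \eqref{eq:cs}, $\tr(\Lambda M^{-1})=\sum_i\|a_i\|_{M^{-1}}^2\le B$.

It remains to show that $m$ cannot reach $T$. Using the current scales, let $R_t=\sum_{i\le t}a_ia_i^\top/b_i$. Scales never decrease, so $R_{t-1}$ is dominated by the matrix $M$ just before $a_t$ was inserted. Thus $\det R_t/\det R_{t-1}\ge1+\eta^2/(4b_t)$ for $t>2n$. All eigenvalues of $R_{2n}$ and $R_m$ lie between $1/(12\lambda m)$ and $(\lambda m/\eps)^2$, so
\[
\lambda n\ge\log\frac{\det R_m}{\det R_{2n}}\ge\frac{\eta^2}8\sum_{t>2n}\frac1{b_t}\ge\frac{\eta^2(m-2n)^2}{48\lambda m}.
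\]
That is, $(m-2n)^2\le48\lambda^6nm$, which is false for $m=\lambda^7n$.
\end{proof}

\section{Replacing the Newton Step by a Sample}\label{sec:sampler}

Define an \emph{iteration} to consist of $\tO(1)$ probes, $\tO(1)$ requests for independent samples of $\N(0,\Lambda^{-1})$, and at most one admissible insertion. Before inserting a constraint with normal parallel to $g$, we may ask for $\|g\|^2_{M^{-1}}$ up to a factor in $[0.9,1.1]$. All requests may depend on the history.

\begin{theorem}\label{thm:ds}
Any sequence of at most $2T$ iterations can be carried out in $\tO(n^{1/2+\omega_{1/2}+o(1)})$ operations. Each request is answered correctly, except on an event of total probability at most $2^{-2\lambda}$.
\end{theorem}

The rest of this section proves the theorem. Let $w=\lceil\sqrt n\rceil$ and $L=\lambda^{10}w$. We group the iterations into \emph{epochs}. An epoch ends after $w$ iterations, or after the iteration in which the growth of $B$ during the epoch reaches $w$. By Proposition~\ref{prop:cut} there are $\tO(\sqrt n)$ epochs. At the time of any probe, $B$ has grown by at most $w$ since the epoch began.

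Let $V_0,M_0,\mu_0$ describe the start of the epoch, and call the constraints present at that time \emph{old}. We store every vector $x$ together with its products $a_i^\top x$ with all old constraints. A linear combination of two stored vectors costs $\tO(n)$. An epoch begins with the following stored vectors:
\begin{itemize}
\item $\mu_0$, the columns of $M_0^{-1}$, and $M_0^{-1}a_i$ for each old $i$;
\item a \emph{pool} of $\tO(w)$ blocks, each an $n\times L$ matrix with columns from $\N(0,M_0^{-1})$;
\item one more such block $\Xi_0$, and $\tO(w)$ spare vectors from $\N(0,M_0^{-1})$;
\item a \emph{bank} of $\tO(w)$ vectors from $\N(0,\Lambda^{-1})$.
\end{itemize}
All of these Gaussian vectors are independent of each other and of the history.

\subsection{The center within an epoch}

Let $V_{\rm old}$ be the sum of the old terms of $V$, with their current scales and forces. Let $N\preceq M_0$ be its Hessian and $x_0$ its minimizer. We maintain $x_0$ exactly, along with a matrix $U$ with at most $w$ columns such that
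\[
N^{-1}=M_0^{-1}+UU^\top .
\]
By the Sherman--Morrison formula, softening an old constraint $i$ appends a multiple of $N^{-1}a_i$ to $U$ and adds a multiple of the same vector to $x_0$. Since $M_0^{-1}a_i$ is stored, this costs $\tO(nw)$. If a softening step ends the epoch, we defer its linear algebra to Section~\ref{sec:recycle}.

Let $A$ have the normals of the $k\le w$ new constraints as rows. Let $D$ be the diagonal matrix of their scales, and put $r_j=\beta_j-\kappa_jb_j$. Then $M=N+A^\top D^{-1}A$, and $\mu$ solves
\begin{equation}\label{eq:ls}
\min_x\ \|x-x_0\|_N^2+\|Ax-r\|_{D^{-1}}^2 .
\end{equation}
With $\Gamma=D+AN^{-1}A^\top$, the solution is $x_0+N^{-1}A^\top\Gamma^{-1}(r-Ax_0)$, and the optimal value is $\mathcal E=\|r-Ax_0\|_{\Gamma^{-1}}^2$. This value determines the cost of a sample.

\begin{lemma}\label{lem:value}
At the time of any probe, $\mathcal E\le13\lambda^2w$.
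\end{lemma}
\begin{proof}
Completing squares gives $\frac12\mathcal E=\min V-\min V_{\rm old}+\frac12\sum_{j\text{ new}}\kappa_j^2b_j$. The last term is at most $2\lambda^2w$, and Lemma~\ref{lem:step} gives $\min V\le\min V_0+2w$.

The old constraints softened in this epoch have current scales summing to at most $2w$. At $\mu_0$, the term of such a constraint has changed by at most $2\lambda b_i$, and its derivative with respect to $s_i$ by at most $2\lambda$. So $V_{\rm old}(\mu_0)\ge\min V_0-4\lambda w$, and \eqref{eq:cs} gives $\|\nabla V_{\rm old}(\mu_0)\|^2_{N^{-1}}\le8\lambda^2w$. Therefore $\min V_{\rm old}\ge\min V_0-4\lambda w-4\lambda^2w$, and the bound follows.
\end{proof}

We cannot afford to multiply a new normal by $M_0^{-1}$, so $\Gamma$ is unknown. Let $\tilde\Gamma$ be obtained from $\Gamma$ by replacing $M_0^{-1}$ with $\Xi_0\Xi_0^\top/L$.

\begin{lemma}\label{lem:embed}
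W.h.p.\ $0.9\,\Gamma\preceq\tilde\Gamma\preceq1.1\,\Gamma$ throughout the epoch. The requested estimates of $\|g\|^2_{M^{-1}}$ can be obtained by the same replacement.
\end{lemma}
\begin{proof}
Choose coordinates with $M_0=I$, and orthonormalize the new normals in order to get $e_1,e_2,\dots$. The block $\Xi_0$ is read only through its products with these normals. So $e_j$ depends on $\Xi_0$ only through $\Xi_0^\top e_1,\dots,\Xi_0^\top e_{j-1}$, and it is orthogonal to $e_1,\dots,e_{j-1}$. Hence the vectors $\Xi_0^\top e_j$ are independent standard Gaussians in $\reals^L$. The singular values of an $L\times w$ standard Gaussian matrix are w.h.p.\ within $\sqrt w+\lambda$ of $\sqrt L$. Thus $\Xi_0^\top/\sqrt L$ preserves squared norms on the span of the new normals up to a factor in $[0.9,1.1]$. Both claims follow, the second because
\[
\|g\|_{M^{-1}}^2=\min_c\ \|g-A^\top c\|_{N^{-1}}^2+\|c\|_D^2 . \qedhere
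\]
\end{proof}

We keep $A\Xi_0$ and $AU$ up to date at a cost of $\tO(nw)$ per new row or column. Forming and inverting $\tilde\Gamma$, or computing a norm estimate, then costs $\tO(w^3)=\tO(n^{3/2})$.

\subsection{Sampling by iterative refinement}

Given $v\ne0$, take an unused block $\Xi$ from the pool and compute, in $\tO(nw)$ operations,
\[
\textsc{Mult}(v)=\Xi\Xi^\top v/L+UU^\top v .
\]
Set $\textsc{Mult}(0)=0$. We claim that $\textsc{Mult}(v)=N^{-1}v+tH+e$, where $H\sim\N(0,M_0^{-1})$ given the history, and where, except with probability $2^{-9\lambda}$,
\begin{equation}\label{eq:mult}
0\le t\le\frac{2\|v\|_{M_0^{-1}}}{\sqrt L},\qquad \|e\|_{M_0}\le\frac{\lambda\|v\|_{M_0^{-1}}}{\sqrt L}.
\end{equation}
To see this, take $M_0=I$ and $\|v\|=1$. The vector $c=\Xi^\top v$ is standard Gaussian and independent of $(I-vv^\top)\Xi$. So we may write $\Xi c=\|c\|^2v+\|c\|(I-vv^\top)H$ with $H$ standard Gaussian. The claim follows because $\|c\|^2=L\pm\lambda\sqrt L/2$ except with probability $2e^{-\lambda^2/32}$.

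Algorithm~\ref{alg:solve} applies these noisy products to \eqref{eq:ls}. The error in $\tilde\Gamma$ persists through the epoch, and later cuts may be aligned with it. For this reason $\tilde\Gamma$ is used only as a preconditioner.

\begin{algorithm}[h]
$x\leftarrow x_0$ and $c\leftarrow0\in\reals^k$\\
\For{$j=1,\dots,2\lambda$}{
$d\leftarrow\tilde\Gamma^{-1}(r-Ax-Dc)$\\
$c\leftarrow c+d$ and $x\leftarrow x+\textsc{Mult}(A^\top d)$
}
Return $x$
\caption{$\textsc{NoisySolve}(x_0,r)$}\label{alg:solve}
\end{algorithm}

\begin{lemma}\label{lem:solve}
If the optimal value of \eqref{eq:ls} is $\mathcal E\le\lambda^3w$, then Algorithm~\ref{alg:solve} returns the solution plus an $M$-blur, in $\tO(n^{3/2})$ operations.
\end{lemma}
\begin{proof}
Let $\rho=r-Ax-Dc$ be the residual. Initially $\|\rho\|_{\Gamma^{-1}}=\sqrt{\mathcal E}$. One step replaces $\rho$ by $(\rho-\Gamma d)-A(tH+e)$. By Lemma~\ref{lem:embed},
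\[
\|\rho-\Gamma d\|_{\Gamma^{-1}}\le\tfrac19\|\rho\|_{\Gamma^{-1}},\qquad \|A^\top d\|_{M_0^{-1}}\le\|d\|_\Gamma\le2\|\rho\|_{\Gamma^{-1}} .
\]
Since $AM_0^{-1}A^\top\preceq\Gamma$, we have $\|Ae\|_{\Gamma^{-1}}\le\|e\|_{M_0}$ and $\E\|AH\|_{\Gamma^{-1}}^2\le w$. By \eqref{eq:tail} and \eqref{eq:mult}, each step multiplies $\|\rho\|_{\Gamma^{-1}}$ by at most $\frac19+6\lambda\sqrt{w/L}\le\frac12$. Summing over the steps,
\begin{equation}\label{eq:sums}
\sum_jt_j\le8\sqrt{\mathcal E/L}\le\eta,\qquad \sum_j\|e_j\|_{M_0}\le4\lambda\sqrt{\mathcal E/L}\le\eta/2 .
\end{equation}

Let $\zeta=\sum_j(t_jH_j+e_j)$. At the end, $x=x_0+N^{-1}A^\top c+\zeta$ and hence $\Gamma c=r-Ax_0-A\zeta-\rho$. Writing $\bar x$ for the exact solution and using the Woodbury identity, we get
\[
x-\bar x=M^{-1}N\zeta-M^{-1}A^\top D^{-1}\rho .
\]
The last term has $M$-norm at most $\|\rho\|\le2^{-2\lambda}\sqrt{\|\Gamma\|\mathcal E}\le\eta/2$, as $\|\Gamma\|$ is polynomially bounded. Since $N\preceq M$ and $N\preceq M_0$, we have $\|M^{-1}Nz\|_M\le\|z\|_{M_0}$ for all $z$. In particular $G_j=\eta M^{-1}NH_j$ has covariance at most $\eta^2M^{-1}$. Now \eqref{eq:sums} shows that $x-\bar x$ is an $M$-blur.
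\end{proof}

To implement $\probe(t)$, draw $z_1\sim\N(0,N^{-1})$, using a spare vector and $U$, and draw $z_2\sim\N(0,D)$. Run Algorithm~\ref{alg:solve} on $(x_0+tz_1,\,r+tz_2)$. The exact solution becomes $\mu+tG$, where
\[
G=M^{-1}(Nz_1+A^\top D^{-1}z_2)\sim\N(0,M^{-1}).
\]
Since $z_2-Az_1\sim\N(0,\Gamma)$, Lemma~\ref{lem:value} and \eqref{eq:tail} keep the optimal value below $\lambda^3w$. The old slacks of the output are carried along with it, and the new ones cost $O(nw)$.

Requests for $\N(0,\Lambda^{-1})$ are served by removing vectors from the bank. When a normal $a$ is inserted, compute $c_j=a^\top Y_j+z_j$ for each remaining bank vector $Y_j$, with fresh $z_j\sim\N(0,1)$. Gaussian regression gives $Y_j=c_ju+Y_j'$, where $u$ is a fixed vector and the $Y_j'\sim\N(0,(\Lambda+aa^\top)^{-1})$ are independent of $c$ and of each other. Multiply the matrix $[Y_1,Y_2,\dots]$ on the right by a Householder reflection whose first column is parallel to $c$, and discard the first column of the result. The term in $u$ cancels in the other columns. They are therefore independent samples of $\N(0,(\Lambda+aa^\top)^{-1})$. This costs $\tO(nw)$.

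There are $\tO(n)$ iterations and $\tO(n)$ softenings, so all the work inside epochs totals $\tO(n^{5/2})$.

\subsection{Recycling the pool}\label{sec:recycle}

Call a matrix product \emph{thin} if one of its dimensions is $\tO(\sqrt n)$ and the other two are $\tO(n)$. We keep $M^{-1}$ and $\Lambda^{-1}$ explicitly at the boundaries between epochs. The formula $M^{-1}\sum_iz_ia_i/\sqrt{b_i}$, with standard Gaussian $z_i$, gives $\tO(w)$ fresh samples of $\N(0,M^{-1})$ for $O(1)$ thin products, and similarly for $\Lambda$. This is how we renew $\Xi_0$, the spare vectors and the bank. The pool has about $n$ columns, which is too many to renew in this way. We repair it instead.

\begin{lemma}\label{lem:recycle}
At the end of an epoch, $O(1)$ thin products and $\tO(n^2)$ further operations suffice to make the columns of the pool independent samples of $\N(0,M_0^{-1})$, independent of the history.
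\end{lemma}
\begin{proof}
Take $M_0=I$ and consider a block $\Xi$ that was used for a unit vector $v$. The algorithm has seen only $c=\Xi^\top v$ and $\Xi c$. Let $\hat c=c/\|c\|$. Given $v$ and $c$, the matrix $(I-vv^\top)\Xi$ is a standard Gaussian matrix on $v^\perp$, and its components along $\hat c$ and orthogonal to $\hat c$ are independent. The latter component has had no effect on the history or on any other block. So, with fresh standard Gaussian vectors $g\in\reals^n$ and $c'\in\reals^L$,
\[
\Xi'=(I-vv^\top)\big(\Xi(I-\hat c\hat c^\top)+g\hat c^\top\big)+v\,c'^\top
\]
is a standard Gaussian matrix, independent of the history and of the other repaired blocks.

In the original coordinates, $g\sim\N(0,M_0^{-1})$, and the only other vector needed is $M_0^{-1}v$. There are $\tO(w)$ blocks, so all these vectors are found by $O(1)$ thin products. Each repair then costs $\tO(nL)$.
\end{proof}

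Finally we pass from $M_0$ to the new $M$. First extend all stored vectors by their products with the new normals, and store $M_0^{-1}a_j$ for the new $j$. Then add the new constraints with scale $1$, and afterwards apply the changes of scale in groups of at most $w$ constraints. Each of these stages replaces a matrix $R\succ0$ by $R_\pm=R\pm F^\top F\succ0$, where $F$ has at most $w$ rows. Put $J_\pm=(I\pm FR^{-1}F^\top)^{-1}$, so that
\[
R_\pm^{-1}=R^{-1}\mp R^{-1}F^\top J_\pm FR^{-1}.
\]
This formula updates the stored inverse and its products with the normals, and it also updates $\Lambda^{-1}$. A pool column $Y\sim\N(0,R^{-1})$ is converted to a sample of $\N(0,R_\pm^{-1})$ by
\[
Y_+=Y-R^{-1}F^\top J_+(FY+z),\quad z\sim\N(0,I),\qquad\text{or}\qquad Y_-=Y+R^{-1}F^\top z,\quad z\sim\N(0,J_-),
\]
with a fresh $z$ for each column. A stage costs $O(1)$ thin products and $O(w^3)$ further operations. Since $B=\tO(n)$, there are $\tO(\sqrt n)$ stages in the whole run. The exact center at the start of each epoch costs $\tO(n^2)$. This completes the proof of Theorem~\ref{thm:ds}.

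\section{Optimization with Noisy Centers}\label{sec:main}

\subsection{The algorithm and its schedule}

Assume for now that $f(x^*)\le-2\eps$. We look for $y$ with $f(y)\le\eps$. Let $Q$ be the ball of radius $\eps$ about $x^*$, so that $f\le-\eps$ on $Q$.

It would not work to ask for a cut at a probe. The cut could be aligned with the noise and pass at distance nearly $\sqrt n$ from the center. Instead we query near a slowly moving average $y$ of the probes. Call an affine function $\ell\le f$ with gradient $g$ \emph{idle} if
\[
\ell(\mu)+\|g\|_{M^{-1}}\le0,\qquad\text{that is, }\ \ell\le0\ \text{ on }\ \mu+E_M .
\]
A cut that is not idle can be inserted. If almost all cuts near $y$ are idle, then a step towards the center lowers the function, even though we know the center only up to a blur. Algorithm~\ref{alg:main} makes one of these two kinds of progress in each iteration.

\begin{algorithm}[h]
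$y\leftarrow0$\\
\While{fewer than $T$ moves have been accepted}{
$y'\leftarrow(1-\tau)y+\tau\,\probe(0)$\\
Form test points $X_j=y'+Z_j$, with the $Z_j\sim\N(0,\sigma^2\Lambda^{-1})$ given by Lemma~\ref{lem:hit}\\
Draw $P_1,\dots,P_{\lambda^2}$ by calls to $\probe(2)$\\
For all $j,k$, estimate $\ell_j(P_k)$ to within $\eps/4$, where $\ell_j$ is the cut at $X_j$\label{line:est}\\
\eIf{some estimate, say that of $\ell_j(P_k)$, exceeds $-\eps/2$}{
Query $\ell_j$, and let $g$ be its gradient\\
$a\leftarrow0.9\,\eta\,g/\sqrt{\hat v}$, where $\hat v$ is the estimate of $\|g\|^2_{M^{-1}}$\\
$\ins(s)$ with $s(x)=a^\top(P_k-x)$
}{
Accept the move: $y\leftarrow y'$
}
}
Return $y$
\caption{\textsc{DescentWithNoisyCenters}}\label{alg:main}
\end{algorithm}

For the analysis we imagine that the oracle chooses $\ell_j$ as soon as $X_j$ is formed. Lemma~\ref{lem:values} in Appendix~\ref{app:values} shows that each estimate in line~\ref{line:est} can be made, w.h.p., with two value queries. So only the inserted cuts are actually requested.

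\begin{lemma}\label{lem:test}
In each iteration, w.h.p., any inserted constraint is admissible, and the move is accepted only if every $\ell_j$ is idle.
\end{lemma}
\begin{proof}
Fix $j$ and let $g$ be the gradient of $\ell_j$. Write $P_k=\mu+2G_k+\xi_k$. These probes are drawn after $g$ is fixed. By \eqref{eq:tail} and \eqref{eq:blur}, for all $k$,
\[
|g^\top\xi_k|\le\|g\|_{M^{-1}},\qquad |g^\top(P_k-\mu)|\le\lambda\|g\|_{M^{-1}} .
\]
Except with probability $\Phi(1)^{\lambda^2}$, some $k$ has $g^\top G_k\ge\|g\|_{M^{-1}}$. If $\ell_j$ is not idle, this $k$ has $\ell_j(P_k)>0$, and the move is not accepted.

If the pair $(j,k)$ is selected, then $\ell_j(P_k)>-\eps\ge\ell_j(x)$ for all $x\in Q$. Hence $g\ne0$ and $s\ge0$ on $Q$. The normalization gives $\eta/2\le\|a\|_{M^{-1}}\le\eta$, and so $|s(\mu)|\le\lambda\eta=1/\lambda$.
\end{proof}

Define the schedule of levels $\theta_0=2$ and $\theta_{t+1}=(1-\tau)\theta_t+\delta$.

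\begin{lemma}\label{lem:invariant}
Each iteration preserves, w.h.p., the following invariant. If $t$ moves have been accepted, then
\[
\P_{Z\sim\N(0,\sigma^2\Lambda^{-1})}\big(f(y+Z)\le\theta_t\big)\ge\Phi(1).
\]
The invariant holds at the start.
\end{lemma}
\begin{proof}
At the start $f(0)\le1$ and $\Lambda=I/2$, so the claim follows from \eqref{eq:tail}. An insertion only increases $\Lambda$, and Lemma~\ref{lem:cool} preserves the invariant.

Consider a move. The first probe of the iteration is $\mu+\xi$ for an $M$-blur $\xi$. Let
\[
C=\{z:\ f(y+z)\le\theta_t,\ \|z\|_M\le1/2\}.
\]
Since $\E\|Z\|_M^2\le\sigma^2n=\lambda^{-2}$, the invariant and \eqref{eq:tail} give $\P(Z\in C)\ge\Phi(1)-q$. Proposition~\ref{prop:cut} gives $p^2\tr(\Lambda M^{-1})\le6\lambda Tp^2\le1$. By Lemma~\ref{lem:absorb}, with probability at least $\Phi(1)+q$ over $Z$ we can write $Z+\tau\xi=z+\tau e$ with $z\in C$ and $\|e\|_M\le1/2$. In that case
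\[
y'+Z=(1-\tau)(y+z)+\tau(\mu+z+e),\qquad z+e\in E_M .
\]
Every idle function is then at most $(1-\tau)\theta_t$ at $y'+Z$. If in addition the oracle's cut at $y'+Z$ is idle, we conclude that $f(y'+Z)\le\theta_{t+1}$.

There are now two cases. If the cut at $y'+Z$ fails to be idle with probability at most $q$, then $y'$ satisfies the invariant with $t+1$. Otherwise Lemma~\ref{lem:hit} shows that w.h.p.\ some $\ell_j$ is not idle, and by Lemma~\ref{lem:test} the move is not accepted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $f(x^*)\le-2\eps$. By Proposition~\ref{prop:cut} there are fewer than $T$ insertions, so Algorithm~\ref{alg:main} stops within $2T=\tO(n)$ iterations. Each uses at most one cut query and $\tO(\sqrt n)$ value queries. Apart from the data structure of Theorem~\ref{thm:ds}, each costs $\tO(n^{3/2})$ operations. By Lemmas~\ref{lem:invariant} and \ref{lem:cool}, the output satisfies
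\[
f(y)\le\theta_T\le2e^{-\lambda}+\delta/\tau\le\eps .
\]

For general $f$, one value query at $0$ places $f(x^*)$ in an interval $[t_-,t_+]$ of length at most $2$, with $f(0)\le t_+$. Run the algorithm on $f-t$ for the midpoint $t$. Abort the run if it meets an undefined operation, or if it exceeds the bounds on work, queries or query norms that hold when $f(x^*)\le t-2\eps$. If the run returns a point whose reported value is at most $t+2\eps$, keep this point and set $t_+=t$. Otherwise set $t_-=t$; in this case $f(x^*)>t-2\eps$. After $O(\log(1/\eps))$ runs we have $t_+-t_-\le\eps$. The last kept point, or $0$ if none was kept, has value at most $t_++3\eps\le f(x^*)+6\eps$. The total failure probability is at most $2^{-\lambda}$. Replacing $\eps$ by $\eps/6$ completes the proof.
\end{proof}

\subsection{Some history on inexact steps and smoothing}

Lazy low-rank updates of an inverse have long been used in interior point methods, and they are central to \cite{LSW,JLSW}. Those cutting plane methods still pay for a matrix-vector product per cut. For explicit linear programs, Cohen, Lee and Song \cite{CLS} avoided this cost by taking a random, unbiased version of the Newton step, and Lee, Song and Zhang \cite{LSZ} did so by sketching. These are the closest predecessors of our approach. In their setting the constraints are known in advance, so the noise has to be small only against a fixed list of them. Here the oracle may answer from a continuum of cuts after seeing the noise. Lemmas~\ref{lem:absorb} and \ref{lem:recycle} address this.

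Line~\ref{line:add} of Algorithm~\ref{alg:insert} is an update of the type used in the online Newton step of Hazan, Agarwal and Kale \cite{HAK}. Revising a constraint when its slack doubles, and counting constraints by a determinant, go back to Atkinson and Vaidya \cite{AV}. Querying at an average of past iterates is familiar from accelerated methods and from Cutkosky's online-to-batch conversion \cite{Cut}. Gaussian smoothing at scale $n^{-1/2}$ is the basic tool of parallel nonsmooth optimization \cite{DBW,BJLLS}. Sampling a Gaussian by perturbing a least-squares problem is standard \cite{PY}, and so is preconditioning by a sketch \cite{RT}. The conditioning argument in Lemmas~\ref{lem:embed} and \ref{lem:recycle} is the one used by Bolthausen \cite{Bol} for iterations driven by a Gaussian matrix.

\begin{thebibliography}{99}\small
\bibitem{AH} J. Abernethy and E. Hazan. Faster convex optimization: simulated annealing with an efficient universal barrier. arXiv:1507.02528, 2015.
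\bibitem{AV} D. Atkinson and P. Vaidya. A cutting plane algorithm for convex programming that uses analytic centers. \emph{Math. Programming}, 69, 1995.
\bibitem{Bol} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.}, 325, 2014.
\bibitem{Bor} C. Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.}, 30, 1975.
\bibitem{BJLLS} S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li and A. Sidford. Complexity of highly parallel non-smooth convex optimization. \emph{NeurIPS}, 2019.
\bibitem{CLS} M. B. Cohen, Y. T. Lee and Z. Song. Solving linear programs in the current matrix multiplication time. \emph{STOC}, 2019.
\bibitem{Cut} A. Cutkosky. Anytime online-to-batch, optimism and acceleration. \emph{ICML}, 2019.
\bibitem{DBW} J. Duchi, P. Bartlett and M. Wainwright. Randomized smoothing for stochastic optimization. \emph{SIAM J. Optim.}, 22, 2012.
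\bibitem{Ehr} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.}, 53, 1983.
\bibitem{HAK} E. Hazan, A. Agarwal and S. Kale. Logarithmic regret algorithms for online convex optimization. \emph{Machine Learning}, 69, 2007.
\bibitem{JLSW} H. Jiang, Y. T. Lee, Z. Song and S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games and its applications. \emph{STOC}, 2020.
\bibitem{KV} A. Kalai and S. Vempala. Simulated annealing for convex optimization. \emph{Math. Oper. Res.}, 31, 2006.
\bibitem{LG} F. Le Gall. Faster algorithms for rectangular matrix multiplication. \emph{FOCS}, 2012.
\bibitem{LSV} Y. T. Lee, A. Sidford and S. Vempala. Efficient convex optimization with membership oracles. \emph{COLT}, 2018.
\bibitem{LSW} Y. T. Lee, A. Sidford and S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. \emph{FOCS}, 2015.
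\bibitem{LSZ} Y. T. Lee, Z. Song and Q. Zhang. Solving empirical risk minimization in the current matrix multiplication time. \emph{COLT}, 2019.
\bibitem{Nel} E. Nelson. The free Markoff field. \emph{J. Funct. Anal.}, 12, 1973.
\bibitem{NN} Y. Nesterov and A. Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
\bibitem{PY} G. Papandreou and A. Yuille. Gaussian sampling by local perturbations. \emph{NIPS}, 2010.
\bibitem{RT} V. Rokhlin and M. Tygert. A fast randomized algorithm for overdetermined linear least-squares regression. \emph{PNAS}, 105, 2008.
\bibitem{ST} V. Sudakov and B. Tsirelson. Extremal properties of half-spaces for spherically invariant measures. \emph{J. Soviet Math.}, 9, 1978.
\bibitem{V} P. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{FOCS}, 1989.
\bibitem{Vem} S. Vempala. A nearly quadratic lower bound for linear optimization over convex bodies in the membership oracle model. arXiv:2609.30215, 2026.
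\end{thebibliography}

\appendix

\section{Evaluating a Cut with Two Function Values}\label{app:values}

\begin{lemma}\label{lem:values}
Let $X=X_j$, $P=P_k$ and $\ell=\ell_j$ be as in Algorithm~\ref{alg:main}. Put $\varphi(t)=f(X+t(P-X))$ and $h=2^{-7\lambda}$. W.h.p.\ the quantity $\varphi(0)+(\varphi(h)-\varphi(0))/h$, computed from value queries, is within $\eps/4$ of $\ell(P)$.
\end{lemma}
\begin{proof}
Since $\ell\le f$ and $\ell(X)\ge\varphi(0)-\delta$,
\[
\frac{\varphi(0)-\varphi(-h)-\delta}h\le\ell(P)-\ell(X)\le\frac{\varphi(h)-\varphi(0)+\delta}h .
\]
So the error is at most $(\Delta+5\delta)/h$, where $\Delta=\varphi(h)+\varphi(-h)-2\varphi(0)\ge0$.

Condition on the history up to the choice of $y'$, and on $P$. The probe $P$ does not use the bank or the test points, so we still have $X\sim\N(y',\sigma^2\Lambda^{-1})$. The function $F(t)=\E\varphi(t)$ is the integral of $f$ against the Gaussian density with mean $y'+t(P-y')$ and covariance $(1-t)^2\sigma^2\Lambda^{-1}$. By Proposition~\ref{prop:cut} and \eqref{eq:tail}, all probes are polynomially bounded, and hence so is $y'$. The same is true of $\|\Lambda\|$, $\|\Lambda^{-1}\|$ and $1/\sigma$. Subtract the constant $f(y')$ from $f$ and differentiate the density twice. As $f$ is Lipschitz, this gives $|F''(t)|\le2^\lambda$ for $|t|\le1/2$. Hence $\E\Delta\le2^\lambda h^2$, and by Markov's inequality $\Delta\le2^{6\lambda}h^2$ w.h.p. The error is then at most $6\cdot2^{-\lambda}\le\eps/4$.
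\end{proof}

\section{Optimization with a Membership Oracle}

\begin{proof}[Proof of Corollary~\ref{cor:body}]
Let $\gamma(x)=\inf\{t>0:x\in t\K\}$ be the gauge of $\K$. It is convex, positively homogeneous and $(1/r)$-Lipschitz, and $\gamma(x)\ge\|x\|$. For a small $\beta>0$ let $\gamma_\beta(x)=\gamma(x)+\beta\|x\|$, and define
\[
F(x)=\hat\theta^\top x+\max\{\gamma_\beta(x)-1,\,0\}.
\]
The point $\bar x=x/\max\{1,\gamma_\beta(x)\}$ lies in $\K$ and satisfies $\hat\theta^\top\bar x=F(\bar x)\le F(x)$. So $F$ has a minimizer in the unit ball. Also $\min F\le\min_{\K}\hat\theta^\top x+\beta$. We apply Theorem~\ref{thm:main} to the $1$-Lipschitz function $rF/3$ with accuracy $r\eps/10$, and rescale the output using a close upper estimate of $\gamma_\beta$. All queries have norm at most $2^\lambda$, and we take $\beta=2^{-10\lambda}$.

Bisection along a ray evaluates $\gamma$, and hence $F$, with $\tO(1)$ membership queries and $\tO(n)$ operations. By homogeneity, to answer a cut query it suffices to find, for a unit vector $x$, a vector $\hat g$ with
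\begin{equation}\label{eq:gaugecut}
\hat g^\top z\le\gamma_\beta(z)\ \text{ for all }z,\qquad \hat g^\top x\ge\gamma_\beta(x)-3\beta .
\end{equation}

(a) By bisection find $u$ with $\gamma(x)-\beta\le u<\gamma(x)$. A separation query at $x/u\notin\K$ gives $d\neq0$ with $d^\top z\le d^\top x/u$ on $\K$. Then $\hat g=u\,d/(d^\top x)$ satisfies \eqref{eq:gaugecut}.

(b) We use finite differences at a random point, as in \cite{LSV}, but arrange them so that the queries are cheap to write. Let $\zeta=2^{-11\lambda}$ and $h=\zeta^3$. Draw $X$ uniformly from $x+[-\zeta,\zeta]^n$, and let $g$ be a subgradient of $\gamma$ at $X$. Let $D_i^-\le g_i\le D_i^+$ be the backward and forward difference quotients of $\gamma$ at $X$, with step $h$ along $e_i$. Integrating along $e_i$ gives $\E(D_i^+-D_i^-)\le h/(r\zeta)$. So, except with probability $n\zeta/r$, we have $D_i^+-D_i^-\le\zeta$ for all $i$.

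By bisection find $u$ with $\zeta h\le u-\gamma(X)\le(1+\zeta)\zeta h$. A membership query at $(X+te_i)/u$ tells us whether $\gamma(X+te_i)\le u$, and it differs from $X/u$ in a single coordinate. If this inequality holds for both $t=h$ and $t=-h$, then $|g_i|\le2\zeta$, and we set $\hat g_i=0$. Otherwise bisection locates, to relative error $\zeta$, a number $t$ with $\gamma(X+te_i)=u$ and $r\zeta h\le|t|\le h$. By convexity $(u-\gamma(X))/t\in[D_i^-,D_i^+]$. We set $\hat g_i=\zeta h/\hat t$, where $\hat t$ is the computed value, so that $|\hat g_i-g_i|=O(\zeta/r)$.

Thus $\|\hat g-g\|\le\beta$. Since $g^\top z\le\gamma(z)$ for all $z$, with equality at $z=X$, the vector $\hat g$ satisfies \eqref{eq:gaugecut}. The rare failures are handled by coupling with an ideal oracle that returns an exact cut whenever this procedure fails. A cut costs $\tO(n)$ membership queries and $\tO(n)$ operations. The $\tO(n)$ cuts and $\tO(n^{3/2})$ values together cost $\tO(n^2)$ membership queries and $\tO(n^{5/2})$ operations.
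\end{proof}

\end{document}
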